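# Gauss Maps and the Mean Curvature Flow of Entire Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $f_0:\mathbb R^n\to\mathbb R^m$ be a locally Lipschitz map that does not increase two-dimensional area. We prove that its graph has a smooth graphical mean curvature flow for all positive time, along which the Gauss map stays in Wang's convex set $\Xi\subset G(n,m)$. There is no assumption on growth, curvature, dimension or codimension, and the area inequality need not be strict. If $f_0$ is Lipschitz, the flow is unique in this class, and its rescalings converge to a self-expander exactly when $f_0$ has an asymptotic cone. The main tool is a maximum principle for the Gauss map coupled with a Jacobi field, which also shows that every area-decreasing minimal graph is stable. No positive bound on the area dilation other than $1$ is preserved by the flow.

## 1 Introduction

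A hypersurface is locally a graph when its Gauss map lies in an open hemisphere, and the convexity of the hemisphere underlies the theory of Ecker and Huisken [5], [6]. They proved that every locally Lipschitz entire graph of codimension one has a smooth mean curvature flow for all time, and that asymptotically conical Lipschitz graphs approach self-expanders.

In higher codimension, the graphs $\Sigma_t$ of $f_t=f(\cdot,t):\mathbb R^n\to\mathbb R^m$ move by mean curvature when

$$\partial_tf=g^{ij}\partial_i\partial_jf,\qquad g_{ij}=\delta_{ij}+\langle\partial_if,\partial_jf\rangle. \tag{1.1}$$

We take $m\ge2$ throughout. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $Df$, completed by zeros. M.-T. Wang [19] showed that the Gauss maps of a mean curvature flow form a harmonic map heat flow, so that compact flows preserve convex subsets of $G(n,m)$. He also showed that

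$$\Xi=\{P\in G(n,m)\mid P\text{ is a graph over }\mathbb R^n\text{ with }\lambda_1\lambda_2\le1\}$$

is convex (see also Jost–Xin [9]), and that $-\ln\Omega$ is convex on $\Xi$, where $\Omega=\prod(1+\lambda_i^2)^{-1/2}$. No closed submanifold of $\mathbb R^{n+m}$ has its Gauss image in $\Xi$, so the natural setting for this set is that of entire graphs. In this paper we prove the theorems of Ecker and Huisken in every codimension, with $\Xi$ in place of the hemisphere.

Call a locally Lipschitz map *area-nonincreasing* if $\lambda_1\lambda_2\le1$ almost everywhere, and put

$$\sigma=\frac{1-\lambda_1^2\lambda_2^2}{(1+\lambda_1^2)(1+\lambda_2^2)}.$$

A *solution from $f_0$* is a continuous map on $\mathbb R^n\times[0,t_*)$ that equals $f_0$ at $t=0$ and solves (1.1) smoothly for $t>0$. It is a *$\Xi$-flow* if its Gauss map lies in $\Xi$ for $t>0$ and $Df$ is bounded on $B_R\times(0,t_1]$ for all $R<\infty$ and $t_1<t_*$.

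**Theorem A.** *Every locally Lipschitz area-nonincreasing map $f_0:\mathbb R^n\to\mathbb R^m$ has a $\Xi$-flow on $[0,\infty)$. For $\psi=\Omega^{1/n}$ and for $\psi=\sigma^{1/2}$, this flow satisfies*

$$\psi(x,t)\ge\Big(1-\frac{2nt}{R^2}\Big)\operatorname*{ess\,inf}_{B_R(x)}\psi(\cdot,0)\qquad\text{for all }x\in\mathbb R^n,\ t>0,\ R>0. \tag{1.2}$$

Tsui and Wang [18] proved long-time existence for smooth area-decreasing maps between compact manifolds under curvature conditions. For entire graphs, Lubbe [13] treated $n=m=2$. The closest result we know is that of Savas-Halilaj and Smoczyk [15], who assume that $m=2$, that $f_0$ is smooth with bounded geometry, and that $\inf\sigma>0$. The last condition forces a bounded gradient. Theorem A removes all of these assumptions. Lipschitz initial data have been treated under a smallness condition by Wang [21] and Koch–Lamm [10], and in the Lagrangian case by Chau, Chen, He and Yuan [2], [3].

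The set of matrices with $\lambda_1\lambda_2\le1$ is not linearly convex, so mollification does not preserve the hypothesis of Theorem A. We get around this by a continuity argument along the maps $sf_0$. The missing approximation theorem then follows from the flow.

**Corollary A.** *Every locally Lipschitz area-nonincreasing map $\mathbb R^n\to\mathbb R^m$ is a locally uniform limit of smooth area-nonincreasing maps whose gradients are locally uniformly bounded and converge almost everywhere.*

Although (1.1) is a system, the problem is well posed for every Lipschitz constant. We write $\|\cdot\|$ for the supremum norm on $\mathbb R^n$. All constants may depend on $n$ and $m$.

**Theorem B.** *Let $f_0$ be area-nonincreasing and $L$-Lipschitz.*

1. *The $\Xi$-flow from $f_0$ is unique, and $\|D^kf_t\|\le C_k(L)\,t^{(1-k)/2}$ for $k\ge1$. If a sequence of such data converges pointwise, the flows converge locally uniformly, and locally smoothly for $t>0$.*
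2. *If $f_0$ and $\tilde f_0$ are $L$-Lipschitz with $\lambda_1\lambda_2\le\theta^2<1$, then $\|f_t-\tilde f_t\|\le C(L,\theta)\|f_0-\tilde f_0\|$ for all $t$.*
3. *If $L\le1$, the $\Xi$-flow is the only solution from $f_0$.*

**Corollary B.** *Let $f$ be the $\Xi$-flow from a Lipschitz area-nonincreasing map $f_0$. The maps $t^{-1/2}f(t^{1/2}x,t)$ converge locally smoothly as $t\to\infty$ if and only if $c(x)=\lim_{r\to\infty}r^{-1}f_0(rx)$ exists for all $x$. The limit is a self-expander, namely the time-one slice of the unique $\Xi$-flow from the cone $c$.*

For $m=2$, convergence to an expander was proved in [15] under the assumptions listed above, together with a power rate in the asymptotically conical condition.

Theorem B rests on an extension of the maximum principle for the Gauss map. Let $S=\pi_1-\pi_2$, where $\pi_1,\pi_2$ are the projections of $\mathbb R^n\oplus\mathbb R^m$ onto its factors. Define an operator $T$ on each normal space by $\langle T\nu,\nu'\rangle=-\langle S\nu,\nu'\rangle$. A *Jacobi field* is a normal field $V$ that solves the linearized flow. We write $V_\Pi$ for its projection to a normal two-plane $\Pi$.

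**Theorem C.** *Let $\Sigma_t$, $0\le t\le t_0$, be a mean curvature flow of a compact manifold with boundary, with Gauss map in the interior of $\Xi$. For every Jacobi field $V$, the function*

$$\max_\Pi\frac{|V_\Pi|^2}{\operatorname{tr}_\Pi T}$$

*attains its maximum at $t=0$ or on the boundary.*

When $m=2$ this function is $|V|^2/2\sigma$, and quotients of that kind have been used to estimate the mean curvature; see Smoczyk–Tsui–Wang [16] and [15]. The new point is an algebraic inequality, Lemma 2.2, valid for all $m$.

**Corollary C.** *A minimal graph with $\lambda_1\lambda_2<1$ over an open subset of $\mathbb R^n$ is stable.*

Lee and Wang [12] proved stability for distance-decreasing maps, and under a bound on $\lambda_1\lambda_2$ that deteriorates with the rank of $Df$. See also Lee–Tsui [11] and the calibrations of Tsai–Wang [17].

Finally, Qiu and Xin [14, §3] left open whether a bound $\lambda_1\lambda_2\le\Lambda<\sqrt2$ is preserved by the flow. It is preserved only for the constant in Theorem A.

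**Theorem D.** *Let $n,m\ge2$ and $0<\Lambda\ne1$. There is a smooth compactly supported $f_0$ with $\lambda_1\lambda_2\le\Lambda$ whose flow has $\lambda_1\lambda_2>\Lambda$ at the origin for all small $t>0$.*

We do not prove uniqueness for data that are only locally Lipschitz. To our knowledge this is open in general even for hypersurfaces; see [4]. For $L>1$, our uniqueness statement is within the class of $\Xi$-flows.

Theorem C is proved in §2, and §3 contains the a priori estimates. Theorems A and B are proved in §4 and §5, and Theorem D in §6.

## 2 Gauss Maps and Jacobi Fields

Let $F$ be the position vector and $A$ the second fundamental form. Put $\square=\frac d{dt}-\Delta$, where $\frac d{dt}$ is taken along the normal motion. The coordinates satisfy $\square x^i=0$, so on a graph $\square=\partial_t-g^{ij}\partial_i\partial_j$.

At a given point, singular value decomposition provides orthonormal bases $E_i$ of $\mathbb R^n$ and $E_{n+\alpha}$ of $\mathbb R^m$ such that

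$$e_i=\frac{E_i+\lambda_iE_{n+i}}{\sqrt{1+\lambda_i^2}},\qquad e_{n+\alpha}=\frac{E_{n+\alpha}-\lambda_\alpha E_\alpha}{\sqrt{1+\lambda_\alpha^2}}$$

are orthonormal tangent and normal bases. With $\tau_i=(1-\lambda_i^2)/(1+\lambda_i^2)$ we have

$$\langle Se_i,e_j\rangle=\tau_i\delta_{ij},\qquad Te_{n+\alpha}=\tau_\alpha e_{n+\alpha},\qquad\langle Se_i,e_{n+\alpha}\rangle=-\sqrt{1-\tau_i^2}\,\delta_{i\alpha}. \tag{2.1}$$

In particular $\min_\Pi\operatorname{tr}_\Pi T=\tau_1+\tau_2=2\sigma$.

The first lemma is essentially known; compare [20] and [14].

**Lemma 2.1** *If the Gauss map lies in $\Xi$, then $\square\ln\Omega\ge c_0|A|^2+\frac1n|\nabla\ln\Omega|^2$ with $c_0=c_0(n,m)>0$. In particular $\square\,\Omega^{1/n}\ge0$.*

*Proof.* Let $h_{\alpha ik}=\langle A(e_i,e_k),e_{n+\alpha}\rangle$ and $p=\min(n,m)$. By [19, (2.2) and §3], $\nabla_k\ln\Omega=-\sum_{i\le p}\lambda_ih_{iik}$ and

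$$\square\ln\Omega=\sum_{k,\,i\le p}\lambda_i^2h_{iik}^2+|A|^2+2\sum_{k,\,i<j\le p}\lambda_i\lambda_jh_{ijk}h_{jik}.$$

The first sum is at least $\frac1n|\nabla\ln\Omega|^2$. Since $x^2+y^2+2\mu xy\ge\frac12(x+y)^2$ for $0\le\mu\le1$, the remaining terms are at least

$$\frac14\sum_k\sum_{i,j\le p}(h_{ijk}+h_{jik})^2+\sum_k\sum_{\max(\alpha,i)>p}h_{\alpha ik}^2.$$

Suppose this quadratic form vanishes. Then every component with an index above $p$ vanishes. The remaining components are skew in the first two indices and symmetric in the last two, so they vanish too. The form is therefore positive definite. $\square$

**Lemma 2.2** *Let $T$ be a self-adjoint operator on a Euclidean space $N$ with $-1\le T\le1$. Let $M=(1-T^2)^{1/2}$ and $V\in N$. Let $\nu_1,\nu_2$ be orthonormal eigenvectors of $W=T-V\otimes V$ for its two lowest eigenvalues $w_1\le w_2$. If $\beta=\langle T\nu_1,\nu_1\rangle+\langle T\nu_2,\nu_2\rangle>0$, then for all $\xi,\eta\in N$,*

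$$\langle(T-w_2)\xi,\xi\rangle+\langle(T-w_1)\eta,\eta\rangle\ge-\frac1\beta\big(\langle M\nu_1,\xi\rangle+\langle M\nu_2,\eta\rangle\big)^2.$$

*Proof.* Write the claim as $Q\ge-\ell^2/\beta$, where $Q$ is a quadratic form and $\ell$ a linear form on $N\oplus N$. Put $V_\alpha=\langle V,\nu_\alpha\rangle$ and $\mu=(w_1-w_2)V_1V_2$.

By continuity we may assume $\mu\ne0$. Indeed, we first replace $(W,V)$ by $(s^2W,sV)$ with $s<1$, so that $-1<T<1$. We then lower $w_1$ and perturb $V$ slightly, keeping the eigenvectors of $W$ fixed and setting $T=W+V\otimes V$.

Since $T\ge W$, the form $Q$ is nonnegative on the hyperplane $\{\xi\perp\nu_1\}$. Thus $Q$ has at most one negative direction.

The vector $\zeta=V_2\nu_1-V_1\nu_2$ is orthogonal to $V$. Hence $T\zeta=w_1V_2\nu_1-w_2V_1\nu_2$, and

$$(T-w_2)\zeta=(w_1-w_2)V_2\nu_1,\qquad(T-w_1)\zeta=(w_1-w_2)V_1\nu_2.$$

Put $z=(V_1M\zeta,V_2M\zeta)$. Since $M$ commutes with $T$, these identities give $Q(z,\cdot)=\mu\ell$.

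Let $U=V_1\nu_1+V_2\nu_2$. Then $U\perp\zeta$ and $TU=w_1V_1\nu_1+w_2V_2\nu_2+|U|^2V$. Therefore

$$\ell(z)=\langle(1-T^2)\zeta,U\rangle=-\langle T\zeta,TU\rangle=-\mu(w_1+w_2+|U|^2)=-\mu\beta.$$

So $Q(z,z)=-\mu^2\beta<0$, and $Q$ must be nonnegative on the $Q$-orthogonal complement of $z$. It follows that $Q(y,y)\ge Q(y,z)^2/Q(z,z)=-\ell(y)^2/\beta$ for every $y$. $\square$

Let $\mathcal B\nu=\sum_{i,j}\langle A(e_i,e_j),\nu\rangle A(e_i,e_j)$. The Jacobi equation is

$$(\nabla_t^\perp-\Delta^\perp)V=\mathcal BV.$$

It holds for the normal part of the variation field of any family of mean curvature flows. Where $\sigma>0$, we define two functions on the bundle of normal two-planes:

$$a=|V_\Pi|,\qquad b=(\operatorname{tr}_\Pi T)^{1/2}.$$

Note that $2\sigma\le b^2\le2$. As in Hamilton's maximum principle for tensors [7] and in [18], we extend an extremal plane by parallel transport.

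**Lemma 2.3** *Suppose $\sigma>0$ at a point, and $\Pi$ minimizes $b^2-a^2$ among the normal two-planes there. Then $\Pi$ has a smooth local extension such that, at the point,*

$$b(\square b-\mathfrak hb)\ge a(\square a-\mathfrak ha)\quad\text{if }a>0,\qquad\quad\square b\ge\mathfrak hb\quad\text{if }V\equiv0.$$

*Here $\mathfrak h\le|A|^2$ is the squared norm of the $\Pi$-component of $A$.*

*Proof.* The plane $\Pi$ is spanned by eigenvectors $\nu_1,\nu_2$ as in Lemma 2.2. Extend them by normal parallel transport, first along radial geodesics and then in time. At the point, $\nabla^\perp\nu_\alpha$, $\Delta^\perp\nu_\alpha$ and $\nabla_t^\perp\nu_\alpha$ vanish.

Put $X_{\alpha k}=\sum_j\langle A(e_k,e_j),\nu_\alpha\rangle e_j$, so that the Euclidean derivative of $\nu_\alpha$ along $e_k$ is $-X_{\alpha k}$. By the flow equation and the Codazzi equation, $\frac d{dt}\nu_\alpha$ and $\Delta\nu_\alpha$ both have tangential part $-\sum_j\langle\nabla_j^\perp H,\nu_\alpha\rangle e_j$. Hence $\square\nu_\alpha=\mathcal B\nu_\alpha$. Also $\square V_\alpha=\langle V,\mathcal B\nu_\alpha\rangle$. Using $W\nu_\alpha=w_\alpha\nu_\alpha$, we obtain

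$$\tfrac12\square(b^2-a^2)=\sum_{\alpha=1}^2\Big(|\nabla V_\alpha|^2+\sum_k\big(w_\alpha|X_{\alpha k}|^2+\langle SX_{\alpha k},X_{\alpha k}\rangle\big)\Big), \tag{2.2}$$

$$b\,\nabla_kb=\langle SX_{1k},\nu_1\rangle+\langle SX_{2k},\nu_2\rangle.$$

Define $Je_i=e_{n+i}$ for $i\le\min(n,m)$ and $Je_i=0$ otherwise. For $X$ tangent, $\nu$ normal and $w\le1$, (2.1) gives

$$\langle SX,X\rangle-w|X|^2\ge\langle(T-w)JX,JX\rangle,\qquad\langle SX,\nu\rangle=-\langle M\nu,JX\rangle.$$

We have $w_1\le w_2\le1$. Lemma 2.2 with $\xi=JX_{1k}$, $\eta=JX_{2k}$ and $\beta=b^2$ therefore gives

$$\langle SX_{1k},X_{1k}\rangle+\langle SX_{2k},X_{2k}\rangle\ge w_2|X_{1k}|^2+w_1|X_{2k}|^2-(\nabla_kb)^2.$$

Insert this in (2.2). Since $w_1+w_2=b^2-a^2$ and $\sum_\alpha|\nabla V_\alpha|^2\ge|\nabla a|^2$, we find

$$\tfrac12\square(b^2-a^2)\ge(b^2-a^2)\mathfrak h-|\nabla b|^2+|\nabla a|^2.$$

Both claims follow from the identity $\frac12\square u^2=u\square u-|\nabla u|^2$. $\square$

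**Lemma 2.4** *Suppose $\sigma>0$. Let $\epsilon=\epsilon(t)\in[0,1)$ and let $\phi$ be a function on the flow, both smooth for $t>0$. Suppose that*

$$G=\ln a-(1-\epsilon)\ln b-\phi$$

*attains a finite maximum, over all normal two-planes and all times in $[0,t_0]$, at an interior point with $t>0$. Then at that point*

$$\square\phi\le\epsilon|A|^2+\epsilon'\ln b+\epsilon^{-1}|\nabla\phi|^2,$$

*where the last term is omitted if $\nabla\phi=0$.*

*Proof.* Let $a,b$ be the values at the maximum, and $\bar a,\bar b$ the values at another plane over the same point. By maximality and concavity,

$$\bar a^2/a^2\le(\bar b^2/b^2)^{1-\epsilon}\le\epsilon+(1-\epsilon)\bar b^2/b^2.$$

With the constant $\kappa=b^2/((1-\epsilon)a^2)$, this says $\bar b^2-\kappa\bar a^2\ge b^2-\kappa a^2$. So Lemma 2.3 applies to the Jacobi field $\sqrt\kappa\,V$, and it gives

$$\frac{\square a}a-(1-\epsilon)\frac{\square b}b\le\epsilon|A|^2.$$

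Along the extension of $\Pi$ we have $\nabla G=0$ and $\square G\ge0$ at the point. Thus

$$\square\phi\le\epsilon|A|^2+\epsilon'\ln b+|\nabla\ln a|^2-(1-\epsilon)|\nabla\ln b|^2.$$

Finally $\nabla\ln a=(1-\epsilon)\nabla\ln b+\nabla\phi$, so $|\nabla\ln a|^2\le(1-\epsilon)|\nabla\ln b|^2+\epsilon^{-1}|\nabla\phi|^2$. $\square$

*Proof of Theorem C.* Take $\epsilon=0$ and $\phi=\delta t$ with $\delta>0$. Lemma 2.4 excludes an interior maximum at positive time. Now let $\delta\to0$. $\square$

*Proof of Corollary C.* If the graph is unstable, some smooth compact subdomain carries a normal field $V\not\equiv0$ that vanishes on the boundary and satisfies $\Delta^\perp V+\mathcal BV=\mu V$ with $\mu>0$. Then $e^{\mu t}V$ is a Jacobi field of the static flow, and it contradicts Theorem C. $\square$

To reach the boundary of $\Xi$ we need a weighted estimate whose constant does not depend on $\inf\sigma$. This is why the exponent in Lemma 2.4 is allowed to vary.

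**Proposition 2.5** *Let $\Sigma_t$, $0\le t\le t_0$, be a smooth flow of entire graphs with $\inf\sigma>0$ and $|A|^2\le K/t$. Let $V$ be a Jacobi field with $|V|/(1+|x|)$ bounded. Then*

$$|V(x_0,t_0)|\le C(K)\sup_x\,e^{-|x-x_0|/(2\sqrt{t_0})}\,\frac{|V(x,0)|}{\sqrt{\sigma(x,0)}}.$$

*Proof.* By translation and scaling, assume $x_0=0$ and $t_0=1/4$. Take

$$\epsilon=\sqrt t,\qquad\phi=\sqrt{1+|x|^2}+2(K+n+2)\sqrt t.$$

Then $G\to-\infty$ as $|x|\to\infty$, so $G$ attains its maximum unless $V\equiv0$. We have $|\nabla\phi|\le1$ and $\square\phi\ge(K+2)/\sqrt t$. On the other hand,

$$\epsilon|A|^2+\epsilon'\ln b+\epsilon^{-1}|\nabla\phi|^2\le\frac{K+\frac14\ln2+1}{\sqrt t}.$$

By Lemma 2.4 the maximum occurs at $t=0$, where $e^G\le e^{-|x|}|V|/\sqrt{2\sigma}$. Now evaluate $G$ at $(0,1/4)$ on a plane containing $V$, and use $b^2\le2$. $\square$

## 3 Interior Estimates

For each $X_0\in\mathbb R^{n+m}$ we have

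$$\square\big(|F-X_0|^2+2nt\big)=0. \tag{3.1}$$

On an entire graph this function tends to infinity with $|x|$, so its minimum does not decrease. Hence, for any solution from $f_0$, every point of $\Sigma_t$ is within distance $\sqrt{2nt}$ of $\Sigma_0$. If $f_0$ is $L$-Lipschitz on the ball of radius $\sqrt{2nt}$ about $x$, it follows that

$$|f(x,t)-f_0(x)|\le(1+L)\sqrt{2nt}. \tag{3.2}$$

The next lemma follows the blow-up method of [22].

**Lemma 3.1** *Let $f$ solve (1.1) on $B_r(x_0)\times(t_0-r^2,t_0]$, with $|Df|\le L$ and Gauss map in $\Xi$. Then $|D^kf(x_0,t_0)|\le C_k(L)\,r^{1-k}$ for $k\ge2$.*

*Proof.* Bounds on $Df$ and $D^2f$ bound $\partial_tf$, and by interpolation they make $g^{ij}$ Hölder continuous in space and time. Schauder estimates then control all higher derivatives. So it suffices to treat $k=2$.

If that estimate fails, the usual point selection and rescaling give a solution on $\mathbb R^n\times(-\infty,0]$ with Gauss map in $\Xi$ and with $|Df|\le L$. It has bounded higher derivatives, $f(0,0)=0$ and $|D^2f(0,0)|=1$.

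Let $\rho=(4\pi|t|)^{-n/2}e^{-|F|^2/4|t|}$. Apply Huisken's monotonicity formula [8], in the weighted form of [5], to the bounded nonnegative function $-\ln\Omega$. By Lemma 2.1,

$$\frac d{dt}\int_{\Sigma_t}(-\ln\Omega)\rho\le-c_0\int_{\Sigma_t}|A|^2\rho.$$

The right side is thus integrable in time, so there are $t_j\to-\infty$ with $|t_j|\int_{\Sigma_{t_j}}|A|^2\rho\to0$.

The maps $f^j(x)=|t_j|^{-1/2}f(|t_j|^{1/2}x,t_j)$ are $L$-Lipschitz, and they are bounded at the origin by (3.2). Since $|D^2f|\le C(L)|A|$, we have $D^2f^j\to0$ in $L^2_{loc}$. A subsequence converges to an affine map, with gradients converging almost everywhere. By dominated convergence, $\lim_j\int_{\Sigma_{t_j}}\rho\le1$.

But $\int_{\Sigma_t}\rho$ is nonincreasing and tends to $1$ as $t\uparrow0$. It is therefore constant, and the flow is self-shrinking. Then $\sup_{\Sigma_t}|A|=|t|^{-1/2}\sup_{\Sigma_{-1}}|A|$, and bounded curvature forces $A\equiv0$. This is a contradiction. $\square$

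Lemma 3.1, (3.2) and the Arzelà–Ascoli theorem give the following compactness statement.

**Lemma 3.2** *Let $f^j$ be $\Xi$-flows whose time intervals exhaust $[0,\infty)$. Suppose $f_0^j\to f_0$ locally uniformly, and $Df^j$ is bounded on each bounded subset of space-time, uniformly for large $j$. Then a subsequence converges locally uniformly, and locally smoothly for $t>0$, to a $\Xi$-flow from $f_0$.*

**Lemma 3.3** *For every $\Xi$-flow, $Df(x,t)\to Df_0(x)$ as $t\to0$ at each point $x$ where $f_0$ is differentiable.*

*Proof.* Consider $r^{-1}(f(x+ry,r^2t)-f_0(x))$ as $r\to0$. By Lemma 3.2, every sequence has a subsequence converging to a $\Xi$-flow $u$ from the linear map $\ell=Df_0(x)$. The components of $u-\ell$ vanish initially and are annihilated by $\partial_t-g^{ij}(Du)\partial_i\partial_j$. By (3.2) they are bounded on finite time intervals. Comparison with $\pm\delta(|y|^2+2nt)$ gives $u=\ell$. Smooth convergence at $(y,t)=(0,1)$ now gives $Df(x,r^2)\to\ell$. $\square$

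Call a smooth map *regular* if all its derivatives of positive order are bounded, and *strict* if moreover $\inf\sigma>0$. We use the standard local theory for a regular map $u$; compare [15, §2].

- There is a unique solution $\Phi_tu$ that is regular uniformly on compact time intervals. It continues as long as its derivatives stay bounded.
- On any compact interval of existence, $\Phi_tu-u$ depends smoothly on $Du$ in the uniform Hölder norms. This is the implicit function theorem, because the equation for $\Phi_tu-u$ involves $u$ only through $Du$ and $D^2u$.

Following [6], we localize with the functions

$$\eta=c_1-c_2\big(|F-X_0|^2+2nt\big),\qquad c_1\in\mathbb R,\quad c_2>0.$$

For $\psi=\Omega^{1/n}$ or $\psi=\sigma^{1/2}$, set $I(t)=\int_{\Sigma_t}(\eta-\psi)_+$.

To prove (1.2) at $(x_0,t_0)$, let $c_1$ be the essential infimum appearing there, which we may assume is positive. Take $c_2=c_1/R^2$ and $X_0=(x_0,f(x_0,t_0))$. Then $I(0)=0$, and $I(t_0)=0$ implies (1.2). So it is enough to show that $I$ is nonincreasing and continuous at $t=0$.

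**Lemma 3.4** *If $u$ is strict, then $\Phi_tu$ exists and is strict for all $t\ge0$, and each $I(t)$ is nonincreasing.*

*Proof.* Work on the maximal interval on which the solution is strict. We claim that $\square\psi\ge0$ in distributions. For $\Omega^{1/n}$ this is Lemma 2.1.

The function $\sqrt{2\sigma}=\min_\Pi b$ is locally the minimum of a compact smooth family of functions, so it is locally semiconcave. By Lemma 2.3 with $V\equiv0$, it is touched from above at every point by a smooth function $b$ with $\square b\ge0$ there. Thus $\square\sqrt\sigma\ge0$ almost everywhere. The singular part of its Hessian is nonpositive, and the claim follows.

By (3.1), $(\eta-\psi)_+$ is a nonnegative Lipschitz subsolution with compact support in space. Since $\frac d{dt}d\mu=-|H|^2d\mu$, the integral $I$ is nonincreasing. This proves (1.2) on the interval in question. Letting $R\to\infty$ shows that the initial lower bounds for $\Omega$ and $\sigma$ persist. By Lemma 3.1 the interval is $[0,\infty)$. $\square$

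The next proposition says that an almost everywhere bound on the initial Gauss map controls every $\Xi$-flow, however it was constructed.

**Proposition 3.5** *Every $\Xi$-flow $f$ from an $L$-Lipschitz map satisfies (1.2). With $L'=(1+L^2)^{n/2}$, it also satisfies*

$$|Df|\le L',\qquad\|D^kf_t\|\le C_k(L)\,t^{(1-k)/2},\qquad\|\partial_tf_t\|\le C(L)\,t^{-1/2}. \tag{3.3}$$

*In particular $f_\tau$ is regular and $f_{\tau+t}=\Phi_tf_\tau$ for $\tau>0$.*

*Proof.* For both choices of $\psi$, Lemma 3.3 and dominated convergence show that $I$ is continuous at $0$.

For $\psi=\Omega^{1/n}$, Lemma 2.1 shows as above that $I$ is nonincreasing. So (1.2) holds for this $\psi$, and letting $R\to\infty$ gives $|Df|\le\Omega^{-1}\le L'$. Lemma 3.1 with $r=\sqrt t$ gives the rest of (3.3).

For $s<1$ the map $sf_\tau$ is strict, and $\Phi_t(sf_\tau)\to f_{\tau+t}$ locally smoothly as $s\uparrow1$. By Lemma 3.4, $I$ is therefore nonincreasing for $\psi=\sigma^{1/2}$ as well. $\square$

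## 4 Existence

Let $\mathcal A(L,\theta)$ be the class of $L$-Lipschitz maps with $\lambda_1\lambda_2\le\theta^2$ almost everywhere. Note that $k\mathcal A(L,\theta)=\mathcal A(kL,k\theta)$. For $\theta<1$, define $\theta'<1$ by

$$1-\theta'^4=\frac{1-\theta^4}{(1+L^2)^2}.$$

Maps in $\mathcal A(L,\theta)$ have $\sigma\ge1-\theta'^4$, and $\sigma\le1-\lambda_1^2\lambda_2^2$ on $\Xi$. Proposition 3.5 therefore gives:

$$\text{every }\Xi\text{-flow from a map in }\mathcal A(L,\theta)\text{ stays in }\mathcal A(L',\theta'). \tag{4.1}$$

*Proof of Theorem A.* Suppose first that $f_0\in\mathcal A(L,\theta)$ with $\theta<1$. Call $s\in(0,1]$ *good* if $sf_0$ has a $\Xi$-flow on $[0,\infty)$.

If $sL\le\frac12$, the mollifications of $sf_0$ are strict. Their flows exist by Lemma 3.4 and obey a common gradient bound by (3.3). So $s$ is good by Lemma 3.2.

Fix $\kappa>1$ with $\kappa\theta'<1$. Suppose $s$ is good, with flow $u$, and let $1\le k\le\min(\kappa,1/s)$. Since $sf_0\in\mathcal A(L,\theta)$, (4.1) shows that the regular maps $ku_\tau$, $\tau>0$, lie in $\mathcal A(\kappa L',\kappa\theta')$. They are therefore strict, and their flows exist for all time with a common gradient bound. As $\tau\to0$ we have $ku_\tau\to ksf_0$, so $ks$ is good by Lemma 3.2. The number $\kappa$ does not depend on $s$. Hence $s=1$ is good after finitely many steps.

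Now let $f_0$ be any locally Lipschitz area-nonincreasing map. Put

$$p_j(x)=\frac{x}{\sqrt{1+|x|^2/j^2}},\qquad f_0^j=\Big(1-\frac1j\Big)f_0\circ p_j.$$

The map $p_j$ is a $1$-Lipschitz diffeomorphism of $\mathbb R^n$ onto $B_j$. So for almost every $x$, the singular values of $Df_0^j(x)$ are at most $1-\frac1j$ times those of $Df_0(p_j(x))$. In particular $f_0^j\in\mathcal A(L_j,1-\frac1j)$ for some $L_j$. Thus $f_0^j$ has a $\Xi$-flow $f^j$, which satisfies (1.2) by Proposition 3.5.

Both choices of $\psi$ are nonincreasing in each singular value. Also $p_j(B_{R'}(x))\subset B_R(x)$ for $R'<R$ and large $j$, locally uniformly in $x$. Therefore (1.2) for $\Omega^{1/n}$ bounds $Df^j$ uniformly on bounded subsets of space-time. Lemma 3.2 gives a $\Xi$-flow from $f_0$. Letting $j\to\infty$ and then $R'\uparrow R$ gives (1.2). $\square$

*Proof of Corollary A.* Take the maps $f_t$ with $t\to0$, and apply Lemma 3.3. $\square$

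## 5 Uniqueness and Self-Expanders

Let $u^r$ be a $C^1$ family of strict $L$-Lipschitz maps such that $r\mapsto Du^r$ is $C^1$ in the uniform Hölder norms. The normal part $V$ of $(0,\partial_r\Phi_tu^r)$ is a Jacobi field of at most linear growth. By (3.3), $|V|$ is comparable to $|\partial_r\Phi_tu^r|$, and $|A|^2\le K(L)/t$. Proposition 2.5 gives

$$|\partial_r\Phi_tu^r(x_0)|\le C(L)\sup_x\,e^{-|x-x_0|/(2\sqrt t)}\,\frac{|\partial_ru^r(x)|}{\sqrt{\sigma(Du^r(x))}}. \tag{5.1}$$

In particular, for a path in $\mathcal A(L,\theta)$, $\theta<1$, made of finitely many such families,

$$\|\Phi_tu^1-\Phi_tu^0\|\le C(L,\theta)\int_0^1\|\partial_ru^r\|\,dr. \tag{5.2}$$

We call the integral the *length* of the path. The straight segment between two maps need not be area-nonincreasing, so we use the flow itself to construct short paths.

*Proof of Theorem B, part 2.* By (4.1) and (3.2), we may replace $f_0,\tilde f_0$ by $f_\tau,\tilde f_\tau$ and let $\tau\to0$ at the end. So, after renaming the constants, assume that $f_0,\tilde f_0\in\mathcal A(L,\theta)$ are regular and that $0<d=\|f_0-\tilde f_0\|<\infty$.

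For $s\in(0,1]$, consider the assertion

$$\|\Phi_t(sf_0)-\Phi_t(s\tilde f_0)\|\le C_s\,d\quad\text{for all }t, \tag{$P_s$}$$

where $C_s$ depends only on $s$, $L$ and $\theta$. If $sL\le\frac12$, it follows from (5.2) applied to the straight segment.

Fix $\theta''\in(\theta',1)$ and $\kappa>1$ with $\kappa\theta''<1$. Assume $(P_s)$, and write $u_t=\Phi_t(sf_0)$ and $\tilde u_t=\Phi_t(s\tilde f_0)$. Both lie in $\mathcal A(L',\theta')$. By interpolation and (3.3),

$$\|Du_t-D\tilde u_t\|^2\le C\|u_t-\tilde u_t\|\,\|D^2u_t-D^2\tilde u_t\|\le C(L)\,C_s\,d\,t^{-1/2}.$$

Take $t_1=(Nd)^2$, where $N$ is large in terms of $C_s$, $L$ and $\theta$. The function $\lambda_1\lambda_2$ is uniformly continuous on bounded sets of matrices, so the segment from $u_{t_1}$ to $\tilde u_{t_1}$ lies in $\mathcal A(L',\theta'')$.

Now follow $u_t$ from $t=0$ to $t_1$, then this segment, and then $\tilde u_t$ back to $t=0$. This path joins $sf_0$ to $s\tilde f_0$ through regular maps in $\mathcal A(L',\theta'')$. By (3.3) its length is at most $(C(L)N+C_s)d$.

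Multiply the path by $k$, where $1\le k\le\min(\kappa,1/s)$. The new path lies in $\mathcal A(\kappa L',\kappa\theta'')$, so (5.2) proves $(P_{ks})$. Finitely many steps give $(P_1)$. $\square$

*Proof of Theorem B, part 1.* The derivative estimates are (3.3). Let $f,\tilde f$ be $\Xi$-flows from $f_0$, and let $\tau>0$ be small.

For $r<1$ the map $rf_\tau$ is strict, with $\sigma\ge(1-r)/(1+L'^2)^2$. Also $|f_\tau(x)|\le C(1+|x|)$ with $C$ independent of $\tau$. By (5.1),

$$|\partial_r\Phi_t(rf_\tau)(x)|\le\frac{C(1+|x|+\sqrt t)}{\sqrt{1-r}}.$$

The right side is integrable up to $r=1$. Hence, for $s<1$,

$$|f(x,\tau+t)-\Phi_t(sf_\tau)(x)|\le C(1+|x|+\sqrt t)\sqrt{1-s},$$

with $C$ independent of $s$ and $\tau$. The same holds for $\tilde f$.

The maps $sf_\tau$ and $s\tilde f_\tau$ lie in $\mathcal A(L',s)$. Part 2 and (3.2) give

$$\|\Phi_t(sf_\tau)-\Phi_t(s\tilde f_\tau)\|\le C(L,s)\sqrt\tau.$$

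Let $\tau\to0$ and then $s\uparrow1$. We obtain $f=\tilde f$. Continuous dependence follows from uniqueness, (3.3) and Lemma 3.2. $\square$

For part 3 we double the variables; see [1] for this method.

*Proof of Theorem B, part 3.* Let $f,\tilde f$ be any two solutions from a $1$-Lipschitz map $f_0$, defined on $[0,t_0]$. On $\Sigma_t\times\tilde\Sigma_t$ put

$$Z=-\langle S(F-\tilde F),F-\tilde F\rangle=|f(x,t)-\tilde f(\tilde x,t)|^2-|x-\tilde x|^2.$$

Then $Z\le0$ at $t=0$, and $Z\le C(1+|x-\tilde x|)$ by (3.2). Suppose $Z$ is positive somewhere. For small $\delta>0$, the function

$$Z-\delta\big(|F|^2+|\tilde F|^2+(4n+1)t\big)$$

then has a positive maximum at a positive time.

Choose orthonormal bases $e_i$ and $\tilde e_i$ of the two tangent spaces there such that $\langle Se_i,\tilde e_j\rangle=c_i\delta_{ij}$ with $0\le c_i\le1$. Differentiate twice along the pair of geodesics with velocities $(e_i,\tilde e_i)$, sum over $i$, and subtract the result from the time derivative. The mean curvature terms cancel, leaving

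$$\delta\le2\sum_i\langle S(e_i-\tilde e_i),e_i-\tilde e_i\rangle. \tag{5.3}$$

Let $B=\sum_i(Se_i\otimes Se_i+\tilde e_i\otimes\tilde e_i)$. The vectors $Se_i\pm\tilde e_i$ are mutually orthogonal and span the range of $B$, and $B$ multiplies them by $1\pm c_i$. So the $n$ largest eigenvalues of $B$ are the numbers $1+c_i$. Since $\pi_1$ is an orthogonal projection of rank $n$, it follows that $\operatorname{tr}(\pi_1B)\le\sum_i(1+c_i)$. Using $S=2\pi_1-1$, we get

$$\sum_i\big(\langle Se_i,e_i\rangle+\langle S\tilde e_i,\tilde e_i\rangle\big)=\operatorname{tr}(SB)=2\operatorname{tr}(\pi_1B)-2n\le2\sum_ic_i.$$

Thus the right side of (5.3) is nonpositive, a contradiction. Hence $Z\le0$, and taking $x=\tilde x$ gives $f=\tilde f$. $\square$

*Proof of Corollary B.* The map $f^r(x,t)=r^{-1}f(rx,r^2t)$ is the $\Xi$-flow from $f_0^r(x)=r^{-1}f_0(rx)$. Suppose $f_0^r\to c$. By Lemma 3.2 and Theorem B, $f^r$ converges to the unique $\Xi$-flow $u$ from $c$. The map $c$ is homogeneous of degree one, so uniqueness gives $u(x,t)=\sqrt t\,u(x/\sqrt t,1)$. Convergence at $t=1$ is the assertion.

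Conversely, suppose $f^r(\cdot,1)$ converges. Then $f^r(x,t)=\sqrt t\,f^{r\sqrt t}(x/\sqrt t,1)$ converges for each $t>0$. By (3.2), $|f^r(x,t)-f_0^r(x)|\le C\sqrt t$ uniformly in $r$. So $f_0^r(x)$ converges as well. $\square$

## 6 Other Bounds on the Area Dilation

*Proof of Theorem D.* Consider the divergence-free vector field

$$Y=(2x_1x_2,\,-\Lambda x_1^2-x_2^2)$$

on $\mathbb R^2$, and let $\varphi$ be its time-one map near the origin. Then $\det D\varphi=1$ and $\varphi(x)=x+Y(x)+O(|x|^3)$. With subscripts denoting derivatives, at the origin we have

$$q:=\sum_{i,j,k}\varphi^j_{ik}\varphi^k_{ij}=\sum_i\operatorname{tr}\big((\partial_iDY)^2\big)=8(1-\Lambda).$$

Differentiating $\ln\det D\varphi=0$ twice gives $\sum_{i,k}\varphi^k_{kii}=q$ there.

On $\mathbb R^n$ let $p(x)=\chi(|x|)x/|x|$. Here $\chi$ is smooth and supported in a short interval, $\chi(r)=r$ near $0$, and $|\chi'|\le1$. Then $p$ is $1$-Lipschitz. Put

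$$f_0=\big(\sqrt\Lambda\,\varphi(p^1,p^2),0,\dots,0\big).$$

This map is smooth and compactly supported, and it satisfies $\lambda_1\lambda_2\le\Lambda$. Near the origin it equals $(\sqrt\Lambda\,\varphi(x_1,x_2),0,\dots,0)$. So at the origin, for $i,j,k\le2$,

$$g^{ij}=\frac{\delta_{ij}}{1+\Lambda},\qquad\partial_kg^{ij}=-\frac{\Lambda(\varphi^i_{jk}+\varphi^j_{ik})}{(1+\Lambda)^2}.$$

Let $\mathcal J$ be the upper left $2\times2$ minor of $D\Phi_tf_0$. At $(x,t)=(0,0)$ we have $\mathcal J=\Lambda$, and (1.1) gives

$$\partial_t\ln\mathcal J=\sum_{i,j,k}\partial_k(g^{ij}\varphi^k_{ij})=\frac q{1+\Lambda}-\frac{2\Lambda q}{(1+\Lambda)^2}=8\Big(\frac{1-\Lambda}{1+\Lambda}\Big)^2>0.$$

Since $\lambda_1\lambda_2\ge\mathcal J$, the theorem follows. $\square$
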